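# Copy-Protection of Point Functions without Assumptions: Arbitrary Challenges, Many Copies, and More

Claude

*Autonomous unpublished manuscript*

## Abstract

Point functions are the basic test case for quantum copy-protection. For one-bit outputs and malicious freeloaders, the known plain-model schemes rest on computational assumptions. The scheme of Kitagawa and Nishimaki uses LWE, and the recent scheme of Behera, Çakan, and Goyal uses indistinguishability obfuscation and LWE. We give efficient schemes that need no assumption and no oracle.

- We copy-protect point functions against unbounded adversaries with exponentially small advantage. Security holds for *every* joint distribution of the point and the challenges, provided the point has enough min-entropy. The result extends to compute-and-compare programs with a public circuit.
- For every polynomial bound $t$, a pirate with $t$ programs cannot serve $t+1$ freeloaders. The same scheme is also $t$-out-of-many secure.
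- We obtain unconditional one-out-of-many unclonable encryption for arbitrary message distributions, and unconditional one-time single-decryptor encryption with strong anti-piracy.

All three results come from one structural statement: however a random stabilizer code state is split, some recipient is no better off than if it held a state independent of the key.

## 1 Introduction

### 1.1 Background

**Copy-protection of point functions.** Aaronson [Aar09] proposed encoding a program in a quantum state that can be run but not shared. His first target was the point function $f_y$, which accepts only the input $y$.

In the security game of Coladangelo, Majenz, and Poremba [CMP20], a pirate splits one protected program between two freeloaders. They receive challenges $x_1,x_2$ and must output $f_y(x_1),f_y(x_2)$ without communicating. The pirate can always hand the program to one freeloader and let the other guess. Write $p^{\mathrm{triv}}$ for the best success probability of this strategy. A scheme is secure if no attack does noticeably better.

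The game depends on the joint distribution of $(y,x_1,x_2)$. The challenges may be equal, independent given $y$, or close to $y$, and a proof for one choice need not cover another.

**What is known.** Kitagawa and Nishimaki [KN23] introduced *one-out-of-many* security, in which the pirate serves $N$ freeloaders and a random one is tested. From LWE, they achieved it for unclonable encryption and for point functions. Their point is uniform, and the challenge is either the point or a fresh uniform string. They also built one-time single-decryptor encryption (SDE) with strong anti-piracy from LWE.

Unclonable encryption with standard security has since been obtained unconditionally [BBC26a, ARS26, Rag26, BBC26b]. Inserted in the compiler of [KN23], it gives copy-protection from LWE for a uniform point and identical challenges of the above form. Behera, Çakan, and Goyal [BCG26] treat correlated challenges and protect point functions and compute-and-compare programs, assuming indistinguishability obfuscation (iO) and LWE. The unconditional scheme of Broadbent et al. [BJL+21] requires one freeloader to evaluate honestly.

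We ask whether assumptions are needed at all, and whether one scheme can handle every challenge distribution.

### 1.2 Our Result

**Copy-protection for all challenge distributions.** Our main result answers both questions.

**Theorem 1.1 (informal).** *There is an efficient plain-model copy-protection scheme for point functions on $n$-bit inputs. A program has $O(\lambda)$ qubits and $O(n\lambda)$ classical bits, and errs with probability at most $2^{-\lambda}$ on each input. Suppose the point has min-entropy at least $c\lambda$, for an absolute constant $c$. Then, for every challenge distribution, unbounded adversaries win with probability at most $p^{\mathrm{triv}}+3\cdot2^{-\lambda}$.*

Here $\lambda$ is a statistical parameter and can be chosen proportional to the available entropy. Any superlogarithmic min-entropy therefore yields negligible errors.

**Many copies and many freeloaders.** We also allow the pirate to hold several programs. We know of no earlier plain-model result of this kind for point functions.

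**Theorem 1.2 (informal).** *For every $t$, Theorem 1.1 holds for $t$ programs and $t+1$ freeloaders, with $O(t\lambda+t^2\log t)$ qubits per program and required min-entropy $O(t^2\lambda+t^3\log t)$. If the pirate serves $N$ freeloaders, where $t<N\le2^\lambda$, a random one succeeds with probability at most*
$$\frac tN+\Big(1-\frac tN\Big)p^{\mathrm{triv}}+3\cdot2^{-\lambda}.$$

The trivial attack attains the main terms of these bounds, in the second case when the freeloaders' challenges are equally hard to guess. Some bound on $t$ is necessary against unbounded pirates (Remark 5.4).

**Unclonable encryption and SDE.** The same tools remove LWE from the other two basic results of [KN23].

**Theorem 1.3 (informal).** *Unconditionally, there is multi-bit unclonable encryption that has both standard and one-out-of-many security for every message distribution and every target function of the message. There is also multi-bit one-time SDE that has strong anti-piracy and is secure under arbitrarily correlated challenge ciphertexts.*

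The two-message, two-freeloader case for unclonable encryption is known [ARS26, BBC26b], and so, through [GZ20], is identical-ciphertext security of one-time SDE.

**Scope.** We need statistical min-entropy, and our compute-and-compare programs reveal their circuit. We do not treat the $k$-point and puncturable functionalities of [BCG26], nor its security with oracle access. We do not improve the predicate encryption of [KN23].

### 1.3 Technical Overview

**The scheme.** We hash $y$ to a key $k$ that names a stabilizer code. The program consists of the hash function and the maximally mixed code state $\rho_k$. To evaluate on $x$, we test membership in the code named by the hash of $x$.

**The obstacle.** For an encrypted bit, the operator describing joint success expands into terms that each involve only two of the three systems. The analysis of [ARS26] uses this structure. With general challenges and a code of small density, a term involving all three systems remains. Bounds on the individual success probabilities do not control it.

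**A hidden state.** We write $\rho_k$ as a mixture of pure stabilizer states $\phi_s$. Each $s$ is compatible with so many keys that the maximal correlation between $s$ and $k$ is exponentially small. A freeloader therefore needs substantial information on $s$ to know anything about $k$.

**A soft threshold.** Let $\psi_s$ be the state after the split. We choose a local test $R_s$ for "this freeloader knows much about $s$" by solving an optimization problem. For every winning effect $B_u$ of this freeloader, where $u$ is its challenge data, and every effect $C$ on the other systems, we prove
$$\mathbb E\langle\psi_s|B_u\otimes C|\psi_s\rangle\ \lesssim\ \mathbb E\operatorname{Tr}(B_u\omega)+\mathbb E\langle\psi_s|R_s\otimes C|\psi_s\rangle .$$
Here $\omega$ is a fixed subnormalized state whose trace is the probability that the test fails.

The interference between $R_s\psi_s$ and $(I-R_s)\psi_s$ need not be small. The optimality conditions for $R_s$ let us absorb it into the two terms on the right, with only a small additive error.

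**Monogamy.** We apply this inequality to the freeloaders in turn. What remains is the event that all $t+1$ of them pass their tests. Two of them would then know much about the same one of the $t$ hidden states, which monogamy of entanglement forbids.

### 1.4 More on Related Work

**Point functions.** Schemes in the quantum random oracle model appear in [CMP20, AKL+22]. Obfuscation-based schemes also appear in [CHV23, CG24]. Using the point as the key of a quantum encryption or authentication scheme is an idea of [CMP20, AK21, BJL+21]. The passage to compute-and-compare programs is from [CMP20]. Collusion-resistant copy-protection of cryptographic functionalities is known from iO [LLQZ22, ÇG24].

**Techniques.** Encodings into Pauli eigenspaces are studied in [ARS26, Rag26, BDF26]. The estimate of $\|H_BH_C\|$ in Lemma 3.2 adapts the Hilbert–Schmidt orthogonality argument of [ARS26]. Simultaneous Goldreich–Levin theorems for a common challenge are proved in [Ana26, CLX26].

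Splitting a state by how well each party performs is a familiar step [Zha20, AKL+22, Ana26]. Those splittings depend on the parties' measurements, whereas ours depends only on their states. Its construction uses the duality for guessing probabilities [KRS09]. Controlling a cross term by projecting onto a convex set was suggested by Ouhabaz's invariance criterion for semigroups [Ouh96].

## 2 Preliminaries

**Notations and conventions.** Hilbert spaces are finite-dimensional and random variables have finite support. An *effect* is an operator $0\le B\le I$. We write $\|\cdot\|$ for the operator or Euclidean norm and $\|\cdot\|_p$ for Schatten norms. A unit vector and its density matrix share a symbol. Identity tensor factors are often omitted.

### 2.1 Quantum Information

We identify a vector $\alpha\in\mathsf B\otimes\mathsf E$ with a matrix whose rows are indexed by $\mathsf B$. Then $(B\otimes C)\alpha=B\alpha C^T$, and the marginal on $\mathsf B$ is $\alpha\alpha^\dagger$. We put $|A|=(AA^\dagger)^{1/2}$.

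If $AA^\dagger\le\sigma$, then $A=\sqrt\sigma\,\Gamma$ for some $\Gamma$ with $\|\Gamma\|\le1$. Hence, for Hermitian $D$,
$$|\operatorname{Tr}(DAA^\dagger)|\le\|D\sqrt\sigma\|_2\|A\|_2. \tag{1}$$
We also use the standard fidelity comparison
$$\operatorname{Tr}(|A||G|)\le\|A^\dagger G\|_1\le\big(\|A\|_2\|G\|_2\operatorname{Tr}(|A||G|)\big)^{1/2}. \tag{2}$$
To see this, note that $\|A^\dagger G\|_1=\||A||G|\|_1$ by polar decomposition. The upper bound is Hölder's inequality with exponents $4,2,4$ for the product $|A|^{1/2}\cdot|A|^{1/2}|G|^{1/2}\cdot|G|^{1/2}$.

**Lemma 2.1 ([Gao15]).** *If projectors $\Pi_1,\dots,\Pi_r$ are measured in order on a state $\rho$, all accept with probability at least $1-4\sum_i\operatorname{Tr}((I-\Pi_i)\rho)$.*

### 2.2 Correlation and Hashing

Random variables $s,u$ are *$\eta$-correlated* if every complex function $f(u)$ of mean zero satisfies $\mathbb E|\mathbb E[f\mid s]|^2\le\eta^2\mathbb E|f|^2$. That is, their maximal correlation is at most $\eta$.

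This relation is symmetric. It is preserved when $u$ is processed with fresh randomness. If independent pairs $(s_i,u_i)$ are each $\eta$-correlated, so are the tuples $(s_i)_i$ and $(u_i)_i$ [Wit75]. Applying the definition entrywise to matrix-valued functions $f(u)$ and $f'(s)$ gives
$$\mathbb E\big\|\mathbb E[f\mid s]-\mathbb Ef\big\|_2^2\le\eta^2\,\mathbb E\|f\|_2^2, \tag{3}$$
$$\big|\mathbb E\operatorname{Tr}(f'^\dagger f)-\operatorname{Tr}\big((\mathbb Ef')^\dagger\,\mathbb Ef\big)\big|\le\eta\big(\mathbb E\|f\|_2^2\;\mathbb E\|f'\|_2^2\big)^{1/2}. \tag{4}$$

The average min-entropy is $\widetilde H_\infty(y\mid e)=-\log_2\mathbb E_e\max_{y_0}\Pr[y=y_0\mid e]$.

**Lemma 2.2 ([DORS08]).** *Let $g$ be a pairwise independent hash function with $r$ output bits, chosen independently of $(y,e)$. If $\widetilde H_\infty(y\mid e)\ge r+2\lambda$, then $(g,e,g(y))$ is within statistical distance $2^{-\lambda}/2$ of $(g,e,U_r)$, where $U_r$ is uniform.*

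## 3 Code States and Their Monogamy

### 3.1 Construction

Let $q=2^\ell$, $\mathbb F=\mathbb F_q$ and $d=q^2$. Let $\operatorname{tr}:\mathbb F\to\{0,1\}$ be the field trace, put $\chi(c)=(-1)^{\operatorname{tr}c}$, and fix an $\mathbb F_2$-basis $e_1,\dots,e_\ell$ of $\mathbb F$.

A *token register* has basis $\{|x\rangle:x\in\mathbb F^2\}$ and consists of $2\ell$ qubits. Its Hermitian Pauli operators have labels $(v,w)\in\mathbb F^2\times\mathbb F^2$ and act by
$$P(v,w)|x\rangle=i^{\operatorname{tr}(v\cdot w)}\chi(w\cdot x)\,|x+v\rangle .$$
Two of them commute exactly when $\operatorname{tr}(v\cdot w'+v'\cdot w)=0$. For $r$ commuting Paulis with $\mathbb F_2$-independent labels, each pattern of eigenvalues has an eigenspace of dimension $d/2^r$.

**Keys and code states.** A key is $k=(z,w,a)\in\mathbb F\times\mathbb F^2\times\{0,1\}^\ell$, viewed as a $4\ell$-bit string. Put $v_z=(1,z)$. The *checks* of $k$ are the commuting operators $P(e_iv_z,e_iw)$ for $i\in[\ell]$. Let $\Pi_k$ project onto the space where the $i$th check has eigenvalue $(-1)^{a_i}$ for every $i$. This space has dimension $q$, and we set $\rho_k=\Pi_k/q$.

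To prepare $\rho_k$, measure the checks on a random basis state, obtaining $a'$. Then apply $P(0,(c,0))$, where $c$ satisfies $\operatorname{tr}(ce_i)=a_i\oplus a_i'$ for all $i$. This takes $\mathrm{poly}(\ell)$ Clifford operations.

**Hidden states.** Choose a uniform symmetric matrix $S\in\mathbb F^{2\times2}$. The Paulis with labels in $L_S=\{(v,Sv):v\in\mathbb F^2\}$ form a maximal commuting family. Choose $\phi_s$ uniformly from their joint eigenbasis, and let $s$ record $S$ and this choice.

Given $s$, sample a key as follows. Take $z$ uniform, put $w=Sv_z$, and let $a$ record the eigenvalues of the checks on $\phi_s$.

**Lemma 3.1.** *The pair $(s,k)$ has the following properties.*

1. *The key $k$ is uniform, and $\mathbb E[\phi_s\mid k]=\rho_k$. Also $\mathbb E\phi_s=I/d$.*
2. *The functions $s\mapsto\langle\phi_s|P|\phi_s\rangle$, for Paulis $P\ne I$, are pairwise orthogonal and have second moment at most $1/d$.*
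3. *The variables $s$ and $k$ are $\eta$-correlated for $\eta=\sqrt{2/q}$.*

*Proof.* For $v\ne0$, the linear map $S\mapsto Sv$ is onto, so $Sv$ is uniform. Given $S$ and $z$, the vector $\phi_s$ is uniform in an orthonormal basis that diagonalizes the checks. Item 1 follows.

For item 2, $\langle\phi_s|P|\phi_s\rangle$ vanishes unless the label of $P$ lies in $L_S$. This happens with probability at most $1/d$. If the labels of distinct $P,P'$ both lie in $L_S$, the product of their eigenvalues has conditional mean $\operatorname{Tr}(PP')/d=0$.

For item 3, draw $k,k'$ independently given $s$. If $z=z'$, then $k=k'$. If $z\ne z'$, then $v_z,v_{z'}$ form a basis of $\mathbb F^2$. In that case $(w,w')$ is uniform subject to $v_{z'}\cdot w=v_z\cdot w'$. Its density relative to the uniform distribution is
$$\sum_{c\in\mathbb F}\chi(cv_{z'}\cdot w)\,\chi(cv_z\cdot w').$$
Moreover, the $2\ell$ checks have independent labels, so $(a,a')$ is uniform and independent of $(w,w')$.

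Let $f$ have mean zero, and put $\hat f_z(\xi)=\mathbb E_{w,a}f(z,w,a)\chi(\xi\cdot w)$. Then
$$\mathbb E|\mathbb E[f\mid s]|^2=\frac1q\mathbb E|f|^2+\sum_{c\in\mathbb F}\mathbb E_{z,z'}\,\mathbf 1[z\ne z']\;\overline{\hat f_z(cv_{z'})}\;\hat f_{z'}(cv_z).$$
The term $c=0$ equals $-\frac1q\mathbb E_z|\hat f_z(0)|^2\le0$. By Cauchy–Schwarz, the other terms sum to at most
$$\frac1q\,\mathbb E_z\sum_{z'}\sum_{c\ne0}|\hat f_z(cv_{z'})|^2\le\frac1q\mathbb E|f|^2 .$$
The last step is Parseval's inequality, since the vectors $cv_{z'}$ are distinct. ∎

### 3.2 Monogamy

Two parties cannot both pass tests that rarely accept a state independent of $s$.

**Lemma 3.2.** *Let $\Lambda$ be a channel from a token register to $\mathsf B\otimes\mathsf C$. Let $F_s,G_s$ be effects on $\mathsf B,\mathsf C$ with $\mathbb EF_s\le\theta I$ and $\mathbb EG_s\le\theta I$. Then*
$$\mathbb E\operatorname{Tr}[\Lambda(\phi_s)(F_s\otimes G_s)]\le\sqrt{3\theta}.$$

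*Proof.* Let $\mathsf A$ be a reference token register, and put $M_s=d\phi_s^T$, so that $\mathbb EM_s=I$. The left side is the expectation, in the Choi state of $\Lambda$, of
$$W=\mathbb E\,M_s\otimes F_s\otimes G_s.$$
Define effects $W_B=\mathbb E\,M_s\otimes F_s\otimes I$ and $W_C=\mathbb E\,M_s\otimes I\otimes G_s$. Since $0\le W\le W_B$ and $W\le W_C$, there are contractions $K,K'$ with $W^{1/2}=KW_B^{1/2}=K'W_C^{1/2}$. Hence
$$\|W\|^2\le\|W_B^{1/2}W_C^{1/2}\|^2\le\|W_BW_C\|.$$
The last step holds because the middle quantity is the spectral radius of $W_BW_C$.

Put $H_B=W_B-\mathbb EF_s$ and $H_C=W_C-\mathbb EG_s$. Both have norm at most one, so $\|W_BW_C\|\le2\theta+\|H_BH_C\|$.

As an operator on $\mathsf A\otimes\mathsf B$, we have $H_B=\sum_{P\ne I}P^T\otimes F_P$, where $F_P=\mathbb E\langle\phi_s|P|\phi_s\rangle F_s$. Lemma 3.1(2) and Bessel's inequality give
$$\operatorname{Tr}_{\mathsf A}H_B^2=d\sum_{P\ne I}F_P^2\le\mathbb EF_s^2\le\theta I.$$
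The same bound holds for $H_C$.

Write $H_B=\sum|a\rangle\langle b|\otimes X_{ab}$ and $H_C=\sum|b\rangle\langle c|\otimes X'_{bc}$ in a basis of $\mathsf A$. The blocks $X_{ab}$ and $X'_{bc}$ act on different registers and therefore commute. For unit vectors $\xi=\sum|a\rangle\xi_a$ and $\zeta=\sum|c\rangle\zeta_c$, Cauchy–Schwarz gives
$$|\langle\xi|H_BH_C|\zeta\rangle|=\Big|\sum_{a,b,c}\langle X'^\dagger_{bc}\xi_a\,|\,X_{ab}\zeta_c\rangle\Big|\le\|\operatorname{Tr}_{\mathsf A}H_C^2\|^{1/2}\,\|\operatorname{Tr}_{\mathsf A}H_B^2\|^{1/2}\le\theta .$$
Thus $\|W\|^2\le3\theta$. ∎

For $t$ tokens, let $s=(s_1,\dots,s_t)$ have independent entries, and put $\phi_s=\bigotimes_i\phi_{s_i}$.

**Lemma 3.3.** *Let $\Lambda$ map $t$ token registers to $\mathsf B_1\otimes\dots\otimes\mathsf B_{t+1}$. Let $R^j_s$ be effects on $\mathsf B_j$ with $\mathbb ER^j_s\le\theta^tI$, where $\theta>0$. Then*
$$\mathbb E\operatorname{Tr}\Big[\Lambda(\phi_s)\bigotimes_jR^j_s\Big]\le t^{2t+2}\sqrt{3\theta}.$$

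*Proof.* Fix $j$ and omit it from the notation. Let $R_i=\mathbb E[R_s\mid s_1,\dots,s_i]$. For $0\le i<t$, let $Q_i$ project onto the eigenvalues of $R_i$ above $\theta^{t-i}$. In particular $Q_0=0$. Put $Q_t=R_s^{1/2}$ and $K_i=Q_i(I-Q_{i-1})$. Telescoping gives
$$R_s^{1/2}=\sum_{i=1}^tQ_t\cdots Q_{i+1}K_i. \tag{5}$$
The contraction $K_i$ depends only on $s_1,\dots,s_i$. Since $Q_i^2\le\theta^{i-t}R_i$,
$$\mathbb E_{s_i}K_i^\dagger K_i\le\theta^{i-t}(I-Q_{i-1})R_{i-1}(I-Q_{i-1})\le\theta I. \tag{6}$$

Let $\psi_s$ purify $\Lambda(\phi_s)$. Expanding each factor by (5) writes $\bigotimes_j(R^j_s)^{1/2}\psi_s$ as a sum of $t^{t+1}$ vectors. In each of them, two parties $j\ne j'$ have the same index $i$. Dropping contractions bounds its squared norm by $\|(K_i^j\otimes K_i^{j'})\psi_s\|^2$.

Fix $s_1,\dots,s_{i-1}$ and average over $s_{i+1},\dots,s_t$. What remains is a fixed channel applied to $\phi_{s_i}$. By (6) and Lemma 3.2, the mean squared norm is at most $\sqrt{3\theta}$. The triangle inequality for $(\mathbb E\|\cdot\|^2)^{1/2}$ finishes the proof. ∎

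## 4 Some Freeloader Is Blind

### 4.1 Tools

**Lemma 4.1 (Soft threshold).** *Let $r$ be a random variable, let $A_r$ be matrices with rows indexed by $\mathsf B$, and let $\kappa>0$. There are $Y_r\ge0$ and $\sigma\ge0$ on $\mathsf B$ such that $L_r=(I+Y_r)^{-1}A_r$ satisfies*
$$\mathbb EY_r\le\kappa I,\qquad L_rL_r^\dagger\le\sigma\ \text{ for all }r,\qquad\kappa\operatorname{Tr}\sigma=\mathbb E\operatorname{Tr}(L_r^\dagger Y_rL_r)\le\tfrac14\mathbb E\|A_r\|_2^2 .$$

*Proof.* The families $(Y_r)$ with $Y_r\ge0$ and $\mathbb EY_r\le\kappa I$ form a compact convex set. Choose one that maximizes $\mathbb E\operatorname{Tr}[A_r^\dagger Y_r(I+Y_r)^{-1}A_r]$.

The derivative of this objective toward another feasible family $(Y_r')$ is $\mathbb E\operatorname{Tr}[(Y_r'-Y_r)L_rL_r^\dagger]$, and it must be nonpositive. So, with $L_r$ held fixed, $(Y_r)$ also maximizes the linear objective $\mathbb E\operatorname{Tr}(Y_r'L_rL_r^\dagger)$.

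The dual of this semidefinite program minimizes $\kappa\operatorname{Tr}\sigma$ subject to $\sigma\ge L_rL_r^\dagger$ for all $r$. Both programs are strictly feasible, so their optima are attained and equal. The last inequality follows from $Y(I+Y)^{-2}\le I/4$. ∎

### 4.2 One Freeloader

**Lemma 4.2.** *Let $0<\delta,\kappa\le1$ and $\eta\le\delta^4\kappa^2$. Let $s$ be a random variable, and let $\psi_s\in\mathsf B\otimes\mathsf E$ have norm at most one. There are effects $R_s$ and an operator $\omega\ge0$ on $\mathsf B$ with*
$$\mathbb ER_s\le\kappa I,\qquad\operatorname{Tr}\omega=\mathbb E\langle\psi_s|(I-R_s)|\psi_s\rangle,$$
*for which the following holds. For every $u$ that is $\eta$-correlated with $s$, all effects $B_u$ on $\mathsf B$, and all effects $C_{s,u}$ on $\mathsf E$,*
$$\mathbb E\langle\psi_s|B_u\otimes C_{s,u}|\psi_s\rangle\le\mathbb E\operatorname{Tr}(B_u\omega)+\mathbb E\langle\psi_s|R_s\otimes C_{s,u}|\psi_s\rangle+4\delta .$$

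*Proof.* Apply Lemma 4.1 to $(\psi_s)$ with parameter $\kappa$, obtaining $Y_s$ and $\sigma$. Define
$$R_s=Y_s(I+Y_s)^{-1},\qquad\alpha_s=(I-R_s)\psi_s,\qquad\beta_s=R_s\psi_s=Y_s\alpha_s,\qquad\omega=\mathbb E\alpha_s\alpha_s^\dagger+\kappa\sigma .$$
Then $\mathbb ER_s\le\mathbb EY_s\le\kappa I$ and $\alpha_s\alpha_s^\dagger\le\sigma$. Also $T:=\operatorname{Tr}\sigma\le1/(4\kappa)$. Since $\kappa T=\mathbb E\langle\psi_s|R_s(I-R_s)|\psi_s\rangle$, the operator $\omega$ has the stated trace.

Write $C=C_{s,u}$ and $\bar B=\mathbb EB_u$. We expand $\psi_s=\alpha_s+\beta_s$ and bound the resulting terms.

**The diagonal terms.** Since $B_u\le I$,
$$\langle\beta_s|B_u\otimes C|\beta_s\rangle\le\langle\psi_s|R_s^2\otimes C|\psi_s\rangle. \tag{7}$$
Let $D_s=\mathbb E[B_u\mid s]-\bar B$. Applying (3) to $B_u\sqrt\sigma$ gives $\mathbb E\|D_s\sqrt\sigma\|_2^2\le\eta^2T$. By $C\le I$ and (1),
$$\mathbb E\langle\alpha_s|B_u\otimes C|\alpha_s\rangle\le\operatorname{Tr}(\bar B\,\mathbb E\alpha_s\alpha_s^\dagger)+\eta\sqrt T\le\operatorname{Tr}(\bar B\,\mathbb E\alpha_s\alpha_s^\dagger)+\delta/2. \tag{8}$$

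**Splitting the cross term.** Put $\alpha'=(I\otimes\sqrt C)\alpha_s$ and $\beta'=(I\otimes\sqrt C)\beta_s=Y_s\alpha'$. As $\alpha'\alpha'^\dagger\le\sigma$, we can write $\alpha'=\sqrt\sigma\,\Gamma$ with $\|\Gamma\|\le1$. Here $\Gamma$ depends on $s$ and $u$. With $A_u=B_u\sqrt\sigma$, the cross term is
$$2\operatorname{Re}\langle\beta_s|B_u\otimes C|\alpha_s\rangle=2\operatorname{Re}\operatorname{Tr}(\beta'^\dagger A_u\Gamma).$$
Note that $\|A_u\|_2^2\le\operatorname{Tr}(B_u\sigma)\le T$.

Apply Lemma 4.1 to $(A_u)$ with parameter $\kappa'=\delta^4\kappa^2$, obtaining $Y_u'$ and $\sigma'$. Put $R_u'=Y_u'(I+Y_u')^{-1}$, and write $A_u=L_u+G_u$ with $G_u=R_u'A_u$. Then
$$\mathbb ER_u'\le\kappa'I,\qquad L_uL_u^\dagger\le\sigma',\qquad\operatorname{Tr}\sigma'\le\frac T{4\kappa'},\qquad\|L_u\|_2,\|G_u\|_2\le\|A_u\|_2 .$$

**The contribution of $G_u$.** We have $|\operatorname{Tr}(\beta'^\dagger G_u\Gamma)|\le\|\beta_s^\dagger G_u\|_1$. Let $u^*$ be a copy of $u$ that is independent of $s$. The first half of (2) gives
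$$\mathbb E\operatorname{Tr}(|\beta_s||G_{u^*}|)\le\mathbb E\|\beta_s^\dagger R'_{u^*}A_{u^*}\|_1\le\sqrt T\;\mathbb E\|R'_{u^*}\beta_s\|_2\le\sqrt{\kappa'T}.$$
By (4), it follows that
$$\mathbb E\operatorname{Tr}(|\beta_s||G_u|)\le(\sqrt{\kappa'}+\eta)\sqrt T\le2\delta^2\kappa\sqrt T.$$
The second half of (2) and Jensen's inequality now yield
$$2\,\mathbb E|\operatorname{Tr}(\beta'^\dagger G_u\Gamma)|\le2(2\delta^2\kappa T)^{1/2}\le\sqrt2\,\delta. \tag{9}$$

**The contribution of $L_u$.** Put $\widetilde Y_s=Y_s(I+\delta Y_s)^{-1}$, so that $Y_s=[Y_s(I+\delta Y_s)]^{1/2}\,\widetilde Y_s^{1/2}$. Cauchy–Schwarz and the arithmetic–geometric mean inequality give
$$\begin{aligned}2\operatorname{Re}\operatorname{Tr}(\alpha'^\dagger Y_sL_u\Gamma)&\le\operatorname{Tr}(\alpha'^\dagger Y_s\alpha')+\delta\|\beta'\|_2^2+\operatorname{Tr}(\widetilde Y_sL_uL_u^\dagger)\\&\le\langle\psi_s|R_s(I-R_s)\otimes C|\psi_s\rangle+\delta+\operatorname{Tr}(\widetilde Y_sL_uL_u^\dagger).\end{aligned} \tag{10}$$

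We have $\mathbb E\widetilde Y_s\le\kappa I$ and $\mathbb E\widetilde Y_s^2\le(\kappa/\delta)I$. Let $D_u'=\mathbb E[\widetilde Y_s\mid u]-\mathbb E\widetilde Y_s$. By (3), with the roles of $s$ and $u$ exchanged,
$$\mathbb E\|D_u'\sqrt{\sigma'}\|_2^2\le\eta^2(\kappa/\delta)\operatorname{Tr}\sigma'.$$
Using (1), we obtain
$$\begin{aligned}\mathbb E\operatorname{Tr}(\widetilde Y_sL_uL_u^\dagger)&\le\kappa\,\mathbb E\|L_u\|_2^2+\eta\sqrt{\kappa T\operatorname{Tr}\sigma'/\delta}\\&\le\kappa\operatorname{Tr}(\bar B\sigma)+\frac{\eta}{8\sqrt{\kappa\kappa'\delta}}\ \le\ \kappa\operatorname{Tr}(\bar B\sigma)+\frac\delta8 .\end{aligned} \tag{11}$$

Add (7)–(11). The terms containing $\bar B$ sum to $\operatorname{Tr}(\bar B\omega)$. The terms containing $C$ combine because $R_s^2+R_s(I-R_s)=R_s$. The errors total $(\frac12+\sqrt2+1+\frac18)\delta<4\delta$. ∎

### 4.3 Many Freeloaders

For integers $\lambda,t\ge1$, set
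$$\delta=\frac{2^{-\lambda}}{8(t+1)},\qquad\theta=\frac{2^{-4\lambda}}{12\,(3t^2)^{2t+2}},\qquad\kappa=2^{-\lambda}\theta^t,\qquad\ell_0=\big\lceil\log_2(2\delta^{-8}\kappa^{-4})\big\rceil .$$
Then $\ell_0=O(t\lambda+t^2\log t)$. From now on $\ell\ge\ell_0$ and $\eta=\sqrt{2/q}$. These choices give
$$\eta\le\delta^4\kappa^2,\qquad(3t^2)^{t+1}\sqrt{3\theta}=2^{-2\lambda}/2. \tag{12}$$

**Theorem 4.3.** *Let $t<N\le2^\lambda$, and let $\Lambda$ map $t$ token registers to $\mathsf B_1\otimes\dots\otimes\mathsf B_N$. Put $\varrho=\Lambda(\phi_s)$. The objects below depend only on $\Lambda$ and $J$. The inequalities hold for all jointly distributed $u_1,\dots,u_N$, each $\eta$-correlated with $s$, and all effects $B^j_{u_j}$ on $\mathsf B_j$.*

1. *For each $J\subseteq[N]$ of size $t+1$, there are $\omega_j\ge0$ with $\sum_{j\in J}\operatorname{Tr}\omega_j\le1$ such that*
$$\mathbb E\operatorname{Tr}\Big[\varrho\bigotimes_{j\in J}B^j_{u_j}\Big]\le\sum_{j\in J}\mathbb E\operatorname{Tr}(B^j_{u_j}\omega_j)+2^{-\lambda}.$$
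2. *There are $\nu_j\in[0,1]$ with $\sum_j\nu_j\le t+2^{-\lambda}$, and $\omega_j'\ge0$ of trace $1-\nu_j$, such that for every $j$,*
$$\mathbb E\operatorname{Tr}(\varrho B^j_{u_j})\le\nu_j+\mathbb E\operatorname{Tr}(B^j_{u_j}\omega_j')+2^{-\lambda}.$$

*Proof.* Let $\psi_s^1$ purify $\Lambda(\phi_s)$.

For item 1, take $J=[t+1]$. For $j=1,\dots,t+1$ in order, apply Lemma 4.2 to $\psi_s^j$ with $\mathsf B=\mathsf B_j$. This yields $R_s^j$ and $\omega_j$. Put $\psi_s^{j+1}=(R_s^j)^{1/2}\psi_s^j$. Then $\operatorname{Tr}\omega_j=\mathbb E\|\psi_s^j\|^2-\mathbb E\|\psi_s^{j+1}\|^2$, so the traces sum to at most one.

Define
$$V_j=\mathbb E\Big\langle\psi_s^j\Big|\bigotimes_{i=j}^{t+1}B^i_{u_i}\Big|\psi_s^j\Big\rangle,\qquad V_{t+2}=\mathbb E\|\psi_s^{t+2}\|^2.$$
In Lemma 4.2, let $C_{s,u_j}$ be the conditional expectation of $\bigotimes_{i=j+1}^{t+1}B^i_{u_i}$ given $(s,u_j)$. We get
$$V_j\le\mathbb E\operatorname{Tr}(B^j_{u_j}\omega_j)+V_{j+1}+4\delta.$$
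Lemma 3.3 and (12) give $V_{t+2}\le2^{-2\lambda}/2$. Summing over $j$ proves item 1.

For item 2, apply Lemma 4.2 to $\psi_s^1$ separately for each $j$. Call the outputs $R_s^j$ and $\omega_j'$, and put $\nu_j=\mathbb E\operatorname{Tr}(\varrho R_s^j)$. Taking $C=I$ gives the stated inequality.

It remains to bound $\sum_j\nu_j$. Measure $\{R_s^j,I-R_s^j\}$ on every register, and let $\mathsf{cnt}$ be the number that accept. Then $\sum_j\nu_j=\mathbb E\,\mathsf{cnt}$.

Color $[N]$ uniformly at random with $t+1$ colors. For a fixed class $J'$, the event that some member accepts has effect
$$I-\bigotimes_{j\in J'}(I-R_s^j)\le\sum_{j\in J'}R_s^j.$$
Its mean is at most $N\kappa I\le\theta^tI$. By Lemma 3.3, every class contains an accepting register with probability at most $t^{2t+2}\sqrt{3\theta}$.

If $\mathsf{cnt}>t$, this event has probability at least $(t+1)!/(t+1)^{t+1}\ge3^{-(t+1)}$ over the coloring. So $\Pr[\mathsf{cnt}>t]\le2^{-2\lambda}/2$ by (12). Hence $\mathbb E\,\mathsf{cnt}\le t+N2^{-2\lambda}/2\le t+2^{-\lambda}$. ∎

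**Corollary 4.4.** *Let $k=(k_1,\dots,k_t)$ be uniform, and let $u$ have any joint distribution with $k$. Theorem 4.3 holds with $\varrho=\Lambda(\bigotimes_i\rho_{k_i})$ and $u_1=\dots=u_N=u$.*

*Proof.* Draw $s$ from its conditional distribution given $k$, using fresh randomness. By Lemma 3.1, $\mathbb E[\phi_s\mid k,u]=\bigotimes_i\rho_{k_i}$. By Lemma 3.1(3) and Section 2.2, $u$ is $\eta$-correlated with $s$. ∎

## 5 Copy-Protection without Assumptions

### 5.1 Definition

For $y\in\{0,1\}^n$ and $\mu\in\{0,1\}^m$, let $f_{y,\mu}(x)$ be $\mu$ if $x=y$ and $\bot$ otherwise. The case $m=0$ is the single-bit output point function. A scheme consists of algorithms $\mathsf{CopyProtect}$ and $\mathsf{Eval}$.

**Definition 5.1 (Piracy experiment).** Let $\mathcal D$ be any distribution of tuples $(y,\mu,\mathsf{aux},(x_j,b_j)_{j\in[N]})$.

1. The challenger samples from $\mathcal D$. It gives the pirate $\mathsf{aux}$ and $t$ independently generated outputs of $\mathsf{CopyProtect}(f_{y,\mu})$.
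2. The pirate produces a state on $N$ registers and sends one register to each freeloader.
3. Freeloader $j$ receives $x_j$, measures its register, and *wins* if it outputs $b_j$.

All parties are computationally unbounded. Let $p_j(\mathsf{aux})$ be the optimal probability of guessing $b_j$ from $x_j$, conditioned on $\mathsf{aux}$. For $J\subseteq[N]$, put
$$p_J^{\mathrm{triv}}=\mathbb E_{\mathsf{aux}}\max_{j\in J}p_j(\mathsf{aux}).$$

Taking $t=1$, empty $\mathsf{aux}$ and $b_j=f_{y,\mu}(x_j)$ recovers the experiments and trivial probabilities of [CMP20, KN23]. Other choices of $(x_j,b_j)$ cover, for example, the game of [CG24], in which the freeloaders must identify the marked point among two candidates.

### 5.2 Construction

Let $\ell=\max\{\ell_0,m+\lambda\}$. For a key $k=(z,w,a)$, write $k\oplus\mu=(z,w,a\oplus(\mu\|0^{\ell-m}))$.

$\mathsf{CopyProtect}(f_{y,\mu})$:

- Choose a uniform affine map $g:\mathbb F_2^n\to\mathbb F_2^{4\ell}$.
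- Output $(g,\rho_{g(y)\oplus\mu})$.

$\mathsf{Eval}((g,\rho),x)$:

- Perform the projective measurement with elements $\Pi_{g(x)\oplus\mu'}$ for $\mu'\in\{0,1\}^m$, and one further element, labelled $\bot$, for their complement.
- Output the label of the outcome.

Evaluation is efficient. It computes the eigenvalues of the checks coherently, copies out the label, and uncomputes.

**Evaluation correctness.** On $x=y$, the output is always $\mu$. On $x\ne y$, the key $g(x)$ is uniform and independent of $g(y)$. The output is therefore $\bot$ except with probability $2^{m-\ell}\le2^{-\lambda}$. By Lemma 2.1, any fixed sequence of $r$ inputs is evaluated correctly with probability at least $1-4r2^{-\lambda}$, so the program is reusable.

**Security.** The following theorem is the formal version of Theorems 1.1 and 1.2.

**Theorem 5.2.** *Let $t<N\le2^\lambda$, and suppose $\widetilde H_\infty(y\mid\mu,\mathsf{aux})\ge4t\ell+2\lambda$ under $\mathcal D$. For every adversary and every $J\subseteq[N]$ of size $t+1$,*
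$$\Pr[\text{all }j\in J\text{ win}]\le p_J^{\mathrm{triv}}+3\cdot2^{-\lambda}.$$
*Moreover,*
$$\frac1N\sum_{j=1}^N\Pr[j\text{ wins}]\le\frac tN+\Big(1-\frac tN\Big)p_{[N]}^{\mathrm{triv}}+3\cdot2^{-\lambda}.$$

*Proof.* Let $g=(g_1,\dots,g_t)$ be the hash functions in the programs. Put $k=(g_i(y)\oplus\mu)_{i\in[t]}$ and $u=(x_j,b_j)_{j\in[N]}$. Let $\Delta$ be the statistical distance of $k$ from uniform, conditioned on $(g,\mathsf{aux})$. The map $g$ is pairwise independent with $4t\ell$ output bits. Lemma 2.2 with $e=(\mu,\mathsf{aux})$ gives $\mathbb E\Delta\le2^{-\lambda}/2$.

Fix $(g,\mathsf{aux})$. The pirate is now a fixed channel $\Lambda$ applied to $\bigotimes_i\rho_{k_i}$. Let $B_u^j$ be the effect with which freeloader $j$ outputs $b_j$ on challenge $x_j$.

Given $\mathsf{aux}$, the variable $u$ is independent of $g$. Measuring a fixed state is just a randomized way to guess $b_j$ from $x_j$. Hence, for every $\omega\ge0$,
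$$\mathbb E\operatorname{Tr}(B_u^j\omega)\le p_j(\mathsf{aux})\operatorname{Tr}\omega. \tag{13}$$

Now make $k$ uniform while keeping the conditional distribution of $u$ given $k$. Where that conditional distribution is undefined, choose it arbitrarily. This moves the distribution of $(k,u)$ by $\Delta$. Every winning probability changes by at most $\Delta$, and (13) holds with $p_j(\mathsf{aux})+\Delta$ in place of $p_j(\mathsf{aux})$.

Corollary 4.4 applies to the modified experiment. Its first part shows that, in the original experiment and conditioned on $(g,\mathsf{aux})$,
$$\Pr[\text{all }j\in J\text{ win}]\le\max_{j\in J}p_j(\mathsf{aux})+2\Delta+2^{-\lambda}.$$
With $p=\max_{j\in[N]}p_j(\mathsf{aux})$, its second part shows that
$$\Pr[j\text{ wins}]\le p+(1-p)\nu_j+2\Delta+2^{-\lambda}.$$
Average the latter bound over $j$, using $\sum_j\nu_j\le t+2^{-\lambda}$. Averaging both bounds over $(g,\mathsf{aux})$ completes the proof. ∎

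Since $\ell_0$ increases with $t$, the same scheme satisfies the theorem for every smaller number of copies.

**Corollary 5.3 (Compute-and-compare programs).** *Protect the program $x\mapsto f_{y,\mu}(Q(x))$ by publishing the circuit $Q$ together with $\mathsf{CopyProtect}(f_{y,\mu})$. If $\widetilde H_\infty(y\mid\mu,Q)\ge4t\ell+2\lambda$, both bounds of Theorem 5.2 hold for every challenge distribution. Here the trivial attack also knows $Q$.*

*Proof.* Take $\mathsf{aux}=Q$ and $b_j=f_{y,\mu}(Q(x_j))$. ∎

*Remark 5.4 (A bound on $t$ is necessary).* The following gentle-measurement attack is standard; see [Aar09]. Consider any scheme for $n$-bit points that is correct with probability $2/3$ on every input. A majority vote over $18n$ independent programs errs with probability at most $e^{-n}$. An unbounded pirate can run this vote coherently on each input in turn. By Lemma 2.1, it learns $y$ except with probability $4(2/e)^n$.

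## 6 Unclonable Encryption and Single-Decryptor Encryption

In this section $t=1$, messages have $m$ bits, $\ell=\max\{\ell_0,m\}$, and $2\le N\le2^\lambda$. Both schemes are perfectly correct and use $O(m+\lambda)$ qubits.

### 6.1 Unclonable Encryption

The key is a uniform $k\in\{0,1\}^{4\ell}$, and the encryption of $\mu$ is $\rho_{k\oplus\mu}$. Decryption measures the checks of $k$. In the security experiment [BL20, KN23], the pirate splits the ciphertext, and the freeloaders then receive $k$.

**Theorem 6.1.** *Let $(\mu,b_1,\dots,b_N)$ have any distribution independent of $k$, and put $p=\max_{j,b}\Pr[b_j=b]$. Any two given freeloaders both output their targets $b_j$ with probability at most $p+2^{-\lambda}$. A random freeloader outputs its target with probability at most*
$$\frac1N+\Big(1-\frac1N\Big)p+2\cdot2^{-\lambda}.$$

*Proof.* Apply Corollary 4.4 to the uniform key $k\oplus\mu$, with $u=(k,b_1,\dots,b_N)$. Since $k$ is independent of $b_j$, the winning effects satisfy $\mathbb E\operatorname{Tr}(B_u^j\omega)\le p\operatorname{Tr}\omega$ for all $\omega\ge0$. The two parts of the corollary give the two bounds. ∎

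If the adversary chooses two messages and every $b_j$ is the challenge bit, then $p=1/2$. The second bound becomes $\frac12+\frac1{2N}+2\cdot2^{-\lambda}$, which is the one-out-of-many security of [KN23].

### 6.2 Single-Decryptor Encryption

The secret encryption key is the classical description $s$, and the decryption key is $\phi_s$. To encrypt $\mu$, sample $k$ given $s$ as in Section 3.1 and output the classical string $k\oplus\mu$. To decrypt, measure the checks on $\phi_s$. These algorithms are efficient by the stabilizer formalism.

In the one-time game, the pirate receives $\phi_s$, chooses $\mu_0,\mu_1$, and produces decryptors. We include in each decryptor's register its circuit description and a classical copy of $(\mu_0,\mu_1)$.

Let $B^j_{k,c}$ be the effect with which decryptor $j$ outputs $c$ on the ciphertext $k\oplus\mu_c$. For a uniform bit $c$, put $W_s^j=\mathbb E[B^j_{k,c}\mid s]$. The strong anti-piracy test [CLLZ21, KN23] measures the observable $W_s^j$ on each of two decryptors. The pirate wins if both outcomes exceed $\frac12+\gamma$.

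**Theorem 6.2.** *The scheme has the following properties against unbounded adversaries.*

1. *For every $\gamma>0$, the pirate wins the strong anti-piracy game with probability at most $2^{-\lambda}/\gamma$.*
2. *Let decryptor $j$ receive an encryption of $\mu_{c_j}$ made with randomness $z_j$. Suppose each pair $(c_j,z_j)$ is uniform and independent of $s$, while different pairs may be arbitrarily correlated. Any two given decryptors both guess their bits with probability at most $\frac12+2^{-\lambda}$. A random one out of $N$ does so with probability at most $\frac12+\frac1{2N}+2\cdot2^{-\lambda}$.*

*Proof.* The variable $(k,c)$ is $\eta$-correlated with $s$. Since $k$ is uniform, the ciphertext is independent of $c$ for each pair of messages. Hence $\mathbb EB^j_{k,c}=I/2$. Item 2 now follows from Theorem 4.3 with $u_j=(k_j,c_j)$.

For item 1, apply (3) to $B^j_{k,c}\,\xi$ for each vector $\xi$. This gives $\mathbb E(W_s^j-I/2)^2\le\eta^2I$. The projector onto the eigenvalues of $W_s^j$ above $\frac12+\gamma$ therefore has mean at most $(\eta/\gamma)^2I$. By Lemma 3.2, both projectors accept with probability at most $\sqrt3\,\eta/\gamma\le2^{-\lambda}/\gamma$. ∎

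Item 2 covers both the identical-ciphertext definition of [GZ20] and the independent-ciphertext definition of [CLLZ21], in the one-time secret-key setting.

## References

[Aar09] S. Aaronson. Quantum copy-protection and quantum money. CCC 2009.

[AK21] P. Ananth and F. Kaleoglu. Unclonable encryption, revisited. TCC 2021.

[AKL+22] P. Ananth, F. Kaleoglu, X. Li, Q. Liu, and M. Zhandry. On the feasibility of unclonable encryption, and more. CRYPTO 2022.

[Ana26] P. Ananth. Non-local search-to-decision over $\mathbb F_2$, and more. arXiv:2608.19091.

[ARS26] P. Ananth, S. Ragavan, and A. Sahai. Unconditional unclonable encryption. arXiv:2607.21551.

[BBC26a] A. Bhattacharyya, A. Broadbent, and E. Culf. The uncloneable bit exists. arXiv:2603.08916.

[BBC26b] A. Bhattacharyya, A. Broadbent, and E. Culf. Unconditional uncloneable encryption of arbitrary messages. arXiv:2607.28561.

[BCG26] A. Behera, A. Çakan, and V. Goyal. Decisional monogamy-of-entanglement for coset states and applications to unclonable cryptography with correlated challenges. arXiv:2608.18841.

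[BDF26] P. Botteron, S. Designolle, and O. Fawzi. Pauli encodings & unclonable encryption. arXiv:2607.28602.

[BJL+21] A. Broadbent, S. Jeffery, S. Lord, S. Podder, and A. Sundaram. Secure software leasing without assumptions. TCC 2021.

[BL20] A. Broadbent and S. Lord. Uncloneable quantum encryption via oracles. TQC 2020.

[CG24] A. Coladangelo and S. Gunn. How to use quantum indistinguishability obfuscation. STOC 2024.

[ÇG24] A. Çakan and V. Goyal. Unclonable cryptography with unbounded collusions and impossibility of hyperefficient shadow tomography. TCC 2024.

[CHV23] C. Chevalier, P. Hermouet, and Q.-H. Vu. Towards unclonable cryptography in the plain model. arXiv:2311.16663.

[CLLZ21] A. Coladangelo, J. Liu, Q. Liu, and M. Zhandry. Hidden cosets and applications to unclonable cryptography. CRYPTO 2021.

[CLX26] A. Coladangelo, Q. Liu, and Z. Xie. Unclonable encryption from BB84 states: a simultaneous Goldreich–Levin reduction. arXiv:2608.17629.

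[CMP20] A. Coladangelo, C. Majenz, and A. Poremba. Quantum copy-protection of compute-and-compare programs in the quantum random oracle model. arXiv:2009.13865.

[DORS08] Y. Dodis, R. Ostrovsky, L. Reyzin, and A. Smith. Fuzzy extractors: how to generate strong keys from biometrics and other noisy data. SIAM J. Comput. 38, 2008.

[Gao15] J. Gao. Quantum union bounds for sequential projective measurements. Phys. Rev. A 92, 2015.

[GZ20] M. Georgiou and M. Zhandry. Unclonable decryption keys. Cryptology ePrint Archive, 2020.

[KN23] F. Kitagawa and R. Nishimaki. One-out-of-many unclonable cryptography: definitions, constructions, and more. TCC 2023. arXiv:2302.09836.

[KRS09] R. König, R. Renner, and C. Schaffner. The operational meaning of min- and max-entropy. IEEE Trans. Inf. Theory 55, 2009.

[LLQZ22] J. Liu, Q. Liu, L. Qian, and M. Zhandry. Collusion resistant copy-protection for watermarkable functionalities. TCC 2022.

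[Ouh96] E.-M. Ouhabaz. Invariance of closed convex sets and domination criteria for semigroups. Potential Analysis 5, 1996.

[Rag26] S. Ragavan. Efficient unclonable encryption from Pauli eigenstates. arXiv:2607.21811.

[Wit75] H. S. Witsenhausen. On sequences of pairs of dependent random variables. SIAM J. Appl. Math. 28, 1975.

[Zha20] M. Zhandry. Schrödinger's pirate: how to trace a quantum decoder. TCC 2020.
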